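# Elementary and finite generation of SL₂ over Laurent polynomial rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $SL_2(\mathbb Z[t^{\pm1}])$ is generated by four elementary matrices. For a field $k$, we prove that $SL_2(k[y^{\pm1},t^{\pm1}])$ is generated by elementary matrices if and only if $k$ has prime order, and that it is finitely generated whenever $k$ is finite.

## 1. Introduction

For a commutative ring $R$, let $E_2(R)$ be the group generated by the elementary matrices $E_{12}(a)$ and $E_{21}(a)$. Let $GE_2(R)$ be generated by $E_2(R)$ and the invertible diagonal matrices, so that $GE_2(R)\cap SL_2(R)=E_2(R)$.

Chernousov, Gille and Pianzola [CGP] end their work on loop reductive groups with a question. Let $k$ have characteristic $0$, and put $R_n=k[t_1^{\pm1},\dots,t_n^{\pm1}]$ and $F_n=k((t_1))\cdots((t_n))$. Let $\mathfrak H$ be an isotropic, simply connected, $F_n$-simple loop group over $R_n$. Is
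$$\mathfrak H(R_n)/\mathfrak H(R_n)^+\longrightarrow \mathfrak H(F_n)/\mathfrak H(F_n)^+$$
an isomorphism? For $SL_2$ the target is trivial, and $\mathfrak H(R_n)^+$ is the normal closure of $E_2(R_n)$. Stavrova [St] answered the question positively in isotropic rank at least $2$, and noted that the case of $SL_2$ with $n=2$ was open. That case belongs to an older problem, on which the following was known.

* Cohn [Co] proved $SL_2(k[y,t])\ne E_2(k[y,t])$. Suslin [Su] proved $SL_n=E_n$ for $n\ge3$ over Laurent polynomial rings over $\mathbb Z$ or a field.
* Bachmuth and Mochizuki [BM] proved $SL_2\neq E_2$ over $D[y^{\pm1},t^{\pm1}]$ for every domain $D$ that is not a field. With Chu's criterion for graded rings [Ch], this left the rings $\mathbb Z[t^{\pm1}]$ and $k[y^{\pm1},t^{\pm1}]$.
* $SL_2(\mathbb Z[t^{\pm1}])$ is not finitely presented [KM, BW]. Its elementary generation and its finite generation were open, as were both questions for $SL_2(\mathbb F_q[y^{\pm1},t^{\pm1}])$; see [BW] and [Ab, §3].
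* Ionin and Semidetnov [IS], building on Abramenko [Ab], recently exhibited a non-elementary matrix over $k[y^{\pm1},t^{\pm1}]$ when $k$ has a nontrivial discrete valuation. They list $k=\mathbb F_p,\overline{\mathbb F}_p,\overline{\mathbb Q},\mathbb C$ as open.

We settle these questions.

**Theorem A.** $SL_2(\mathbb Z[t^{\pm1}])=E_2(\mathbb Z[t^{\pm1}])$. This group is generated by $E_{12}(1)$, $E_{21}(1)$, $E_{12}(t^{-1})$ and $E_{21}(t)$.

**Theorem B.** $SL_2(\mathbb F_q[y^{\pm1},t^{\pm1}])$ is finitely generated for every $q$. If $q$ is prime, it equals $E_2(\mathbb F_q[y^{\pm1},t^{\pm1}])$.

**Theorem C.** For every field $k$ there is a homomorphism $\Phi:GL_2(k[y^{\pm1},t^{\pm1}])\to\bar k/\mathbb Z\!\cdot\!1$ that is trivial on $GE_2$ and satisfies $\Phi(C(c))=c$ for $c\in k$, where
$$C(c)=\begin{pmatrix}1-c(t-1)(y-1)&c(t-1)^2\\-c(y-1)^2&1+c(t-1)(y-1)\end{pmatrix}.$$

Thus $SL_2(k[y^{\pm1},t^{\pm1}])$ is elementary exactly when $k=\mathbb F_p$. The question of [CGP] has a negative answer for $SL_2$ and $n=2$ over every field of characteristic $0$. With [BM, Ch] we obtain a complete classification.

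**Corollary.** Among the rings $D[X_1^{\pm1},\dots,X_n^{\pm1},Y_1,\dots,Y_m]$ of dimension at least $2$, with $D$ a field or $\mathbb Z$, the equality $SL_2=E_2$ holds exactly for $\mathbb Z[t^{\pm1}]$ and $\mathbb F_p[y^{\pm1},t^{\pm1}]$.

**Method.** As in [BW], the underlying space is a product of two Bruhat–Tits trees. Its vertices are rank two bundles $\mathcal E$ on $\mathbb P^1_A$, where $A=\mathbb Z$ or $k[y^{\pm1}]$. We perform peak reduction with respect to the order of $H^1(\mathcal E(-1))$, an arithmetic form of the tau function of loop group theory. The arithmetic input is Minkowski's theorem over $\mathbb Z$, and theorems of Vaserstein–Liehl and Weil over $\mathbb F_q[y^{\pm1}]$. Theorem C comes from the Toda-type bilinear identity satisfied by tau functions.

## 2. Planes and levels

Let $A$ be a principal ideal domain with fraction field $K$. Put
$$R=A[t^{\pm1}],\qquad \Lambda=K[t^{\pm1}],\qquad G=GL_2(R).$$
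We often take elements of $K^\times$ modulo $A^\times$. For an $A$-module $X$ of finite length, $\operatorname{ord}X$ is the product of its invariant factors.

A *cusp* is a rank one direct summand of $\Lambda^2$, and $\infty=\Lambda(1,0)$. A *plane* is a $K$-space $V=\langle u,v\rangle=Ku+Kv$, where $(u,v)$ is a $\Lambda$-basis of $\Lambda^2$. Each nonzero $u\in V$ generates a cusp, also written $u$ and called a *cusp of $V$*. The planes $V$ and $tV$ have the same cusps.

We have $\det(V,V)=Kt^m$ for some $m=m(V)$. Put $[u,v]=t^{-m}\det(u,v)$ on $V$. Since $\Lambda^2=\bigoplus_j t^jV$, each $x\in\Lambda^2$ has a constant term $x_0\in V$. Define
$$M_+=R^2\cap V[t],\qquad M_-=R^2\cap V[t^{-1}],\qquad L_\pm=L_\pm(V)=\{x_0:x\in M_\pm\}.$$
The $A$-module $Q(V)=R^2/(M_+\oplus t^{-1}M_-)$ is torsion. It is finitely generated, because the denominator contains $t^jA^2$ for large $|j|$. The *level* of $V$ is
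$$\tau(V)=\operatorname{ord}Q(V).$$
These constructions are $G$-equivariant and commute with localization of $A$. The substitution $t\mapsto t^{-1}$ preserves levels and exchanges the two signs.

**Lemma 2.1.** $V[t]$ has a $K[t]$-basis that is an $R$-basis of $R^2$. The module $L_+$ is free of rank two, and $[L_+,L_+]=A$. The same holds for $V[t^{-1}]$ and $L_-$.

*Proof.* One reaches $V[t]$ from some $t^{-n}K[t]^2$ by finitely many steps $P\supsetneq P'\supsetneq tP$. Suppose $P$ has a basis $b_1,b_2$ of the required kind. Change it by $SL_2(A)$ so that $b_1$ spans $P'/tP$. Then $b_1,tb_2$ is such a basis of $P'$.

For the resulting basis of $V[t]$ we have $M_+=A[t]b_1+A[t]b_2$ and $t^m[(b_1)_0,(b_2)_0]=\det(b_1,b_2)\in R^\times$. ∎

Hence $x\in V$ is a primitive vector of $L_\pm$ if and only if $[x,L_\pm]=A$. Two vectors of $L_\pm$ form a basis if and only if their bracket is a unit.

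Let $u_\pm$ generate $Ku\cap L_\pm$. The cusp $u$ is *special* in $V$ if $Au_+=Au_-$. It is *integral* in $V$ if $u_+,u_-\in R^2$. Integral cusps are special, since $V\cap R^2\subset L_+\cap L_-$. The plane is *degenerate* if $L_+=L_-$.

**Lemma 2.2.** Let $V=\langle u,v\rangle$ and $V'=\langle u,tv\rangle$.

(a) $\tau(V')=[u_+,v_-]\,\tau(V)$.

(b) Suppose $[u,v]\in A^\times$. If $u$ is primitive in $L_+(V)$, then $tv$ is primitive in $L_+(V')$. If $v$ is primitive in $L_-(V)$, then $u$ is primitive in $L_-(V')$.

(c) $\tau(V)=1$ if and only if $V$ is spanned by an $R$-basis of $R^2$.

*Proof.* Using primes for objects attached to $V'$, we have
$$M'_+=\{x\in M_+:x_0\in Ku\},\qquad t^{-1}M'_-=\{x\in M_-:x_0\in Kv\}.$$

(a) The finitely generated module $X=R^2/(M'_++t^{-1}M_-)$ has rank one, and $f(x)=[u_+,x_0]$ identifies $X\otimes K$ with $K$. Choose $x\in M_+$ with $f(x)=1$ and $x'\in M_-$ with $x'_0=v_-$. Then $Q(V)=X/Ax$ and $Q(V')=X/Ax'$. Their orders have ratio $f(x')/f(x)$.

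(b) The description of $M'_+$ gives $[L'_+,tv]=[Au_+,v]$. This proves the first assertion, and the second is symmetric.

(c) If $Q(V)=0$, decompose $x\in M_-$ along $M_+\oplus t^{-1}M_-$. Its first component is $x_0$. So $L_-\subset R^2$, and a basis of $L_-$ is an $R$-basis. The converse is clear. ∎

Fix a cusp and a generator $s\in R^2$ of it with coprime entries. Every plane having this cusp contains $s$ after multiplication by a power of $t$. Put $\delta=\det(s,\cdot)$. For $f\in R$ define $T_f\in SL_2(R)$ by $T_f(x)=x+f\delta(x)s$.

The ideal $I=\delta(R^2)$ contains a nonzero element of $A$ and is nonzero modulo every prime of $A$. So $R/I$ has finite length over $A$, and $t^{-1}$ is integral over $A$ in $R/I$. Therefore
$$I\cap(1+tA[t])\neq\emptyset.\tag{1}$$

**Lemma 2.3.**

(a) There is $\nu\in A$ such that $\nu\mid\tau(V)$ for all planes $V\ni s$, with equality if and only if $s$ is integral in $V$.

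(b) If $s$ lies in and is integral in both $V$ and $\tilde V$, and $m(V)=m(\tilde V)$, then $\tilde V=T_fV$ for some $f\in R$.

*Proof.* (a) Put $I_+=I\cap t^mA[t]$ and $I_-=I\cap t^mA[t^{-1}]$. Then $\delta M_\pm\subset I_\pm$. The kernel $Rs$ of $\delta$ lies in $M_++t^{-1}M_-$, so
$$\tau(V)=\nu\cdot\operatorname{ord}(I_+/\delta M_+)\cdot\operatorname{ord}(I_-/\delta M_-),\qquad \nu=\operatorname{ord}\bigl(I/(I_+\oplus t^{-1}I_-)\bigr).$$
Here $\nu$ is independent of $m$.

For $x\in M_+$, the coefficient of $t^m$ in $\delta(x)$ is $[s,x_0]$. If $\delta M_+=I_+$, then (1) gives $[s,L_+]=A$. Conversely, $[s,L_+]=A$ gives $I_+=\delta M_++tI_+$. As a power of $t$ kills $I_+/\delta M_+$, this quotient then vanishes. The other sign is symmetric.

(b) Write $V=\langle s,v\rangle$ and $\tilde V=\langle s,v+gs\rangle$, where $\delta(v)=t^m$ and $g\in\Lambda$ has constant term $0$. We must show $g\in R$. By integrality, $R^2$ contains vectors
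$$x=\alpha s+\beta v,\qquad \tilde x=\tilde\alpha s+\tilde\beta(v+gs),$$
with $\alpha,\tilde\alpha\in K[t]$ and $\beta,\tilde\beta\in1+tA[t]$. Since $\beta\tilde x-\tilde\beta x\in Rs$, we get $\beta\tilde\beta g\in R+K[t]$. As $\beta\tilde\beta$ is invertible in $A[[t]]$, the coefficients of negative powers of $t$ in $g$ lie in $A$. Positive powers are symmetric. ∎

Let $u$ be primitive in $L_+(V)$. Choose $v\in V$ with $[u,v]\in A^\times$, and put $V_n=\langle u,t^nv\rangle$. The *depth* $r=r(V,u)$ is the least $n\ge1$ with $u\notin L_+(V_n)$. It does not depend on $v$, because $u\in L_+(V_n)$ means $u\in R^2+tK[t]u+t^{n+1}V[t]$.

**Lemma 2.4.** For $1\le n\le r$, the vector $t^nv$ is primitive in $L_+(V_n)$. For $n<r$, the vector $u$ is primitive in $L_+(V_n)$ and has depth $r-n$. If $u\notin R^2$, then $r$ is finite.

*Proof.* The first two statements follow inductively from Lemma 2.2(b).

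If $u\notin R^2$, then $Ku\cap R^2$ is generated by $s=du$ with $d\in A$ a nonunit. By (1), choose $x\in R^2$ with $\det(s,x)\in t^m(1+tA[t])$. For large $n$ we have $t^nx\in V_n[t]$. Then $1/d\in[u,L_+(V_n)]$, so $u\notin L_+(V_n)$. ∎

**Lemma 2.5 (Rigidity).** Let $r\ge1$, and let $(u_i,v_i)$, $i\in\mathbb Z$, be bases of $\Lambda^2$ with
$$(u_{i+1},v_{i+1})=(v_i+a_iu_i,\ t^{-r}u_i),\qquad a_i\in A^\times .$$
Suppose each $(u_i,v_i)$ is an $A$-basis of $L_-(\langle u_i,v_i\rangle)$. Then each is an $R$-basis of $R^2$.

*Proof.* Put $z=t^{-1}$, $\mathcal G=GL_2(A((z)))$ and $\mathcal N=1+zM_2(K[[z]])$. By Lemma 2.1, the matrix $h_i$ with columns $u_i,v_i$ lies in $\mathcal{GN}$. This set is stable under right multiplication by $GL_2(A[[z]])$, which normalizes $\mathcal N$.

The recursions $\xi_i=a_i+z^r/\xi_{i+1}$ and $\eta_{i+1}=z^r/(\eta_i-a_i)$ are solved by $z$-adically convergent continued fractions $\xi_i\in A[[z]]^\times$ and $\eta_i\in z^rA[[z]]^\times$. With $X_i=\begin{pmatrix}\xi_i&\eta_i\\1&1\end{pmatrix}\in GL_2(A[[z]])$ we have
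$$h_{i+1}X_{i+1}=h_iX_i\operatorname{diag}(\xi_{i+1},\eta_{i+1}).$$
Write $h_0X_0=\gamma h$ with $\gamma\in\mathcal G$ and $h=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\mathcal N$. Then $h\operatorname{diag}(1,z^{rn})\in\mathcal{GN}$ for all $n\in\mathbb Z$.

For $n>0$, choose $\mu\in\mathcal N$ with $h\operatorname{diag}(1,z^{rn})\mu\in\mathcal G$. The first column of this matrix lies in $A[[z]]^2$ and is congruent to $\mu_{11}(a,c)$ modulo $z^{rn}$. Letting $n$ grow gives $c/a\in A[[z]]$. Negative $n$ likewise give $b/d\in A[[z]]$. Since $\det h\in1+zA[[z]]$, it follows that $ad\in1+zA[[z]]$.

The series $a$ and $d$ have bounded denominators, because $h_0$ does. For each prime of $A$, the minimal valuation of the coefficients is additive on such series, by Gauss's lemma. It is at most $0$ for each of $a,d$, and it is $0$ for $ad$. So $a,d\in A[[z]]$. Hence $h_0\in\mathcal G\cap GL_2(\Lambda)=GL_2(R)$, and the recursion gives the same for every $h_i$. ∎

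## 3. Peak reduction

Assume now that $A$ is Euclidean and is additively generated by its units. Fix a total order $\prec$ on $K^\times/A^\times$ that is compatible with multiplication and well-orders the classes of nonzero elements of $A$. Nonunits of $A$ are then $\succ1$.

The *Farey graph* of a free $A$-module of rank two has the lines as vertices. Two lines are adjacent when their generators form a basis. This graph is connected. The neighbours $e_2+ae_1$ of a vertex $e_1$ also span a connected subgraph, since the units generate $A$. Consequently:

**(F)** The Farey graph remains connected after a set of pairwise nonadjacent vertices is deleted.

Let $GE_2(R)\subset H\subset G$ be a subgroup. A *link* is either the set of cusps of a plane or a set $gH\infty$ with $g\in G$. Write $u\sim_\tau v$ if $u$ and $v$ are joined by a chain of overlapping links in which all planes have level $\prec\tau$. This is a $G$-invariant equivalence relation.

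**Proposition 3.1.** Suppose that

**(M)** in every plane $V$, all nonspecial cusps are equivalent under $\sim_{\tau(V)}$.

Then $H=G$.

*Proof.* Fix $\tau\ne1$ and write $\sim$ for $\sim_\tau$. In Steps 1–3 all planes have level $\tau$. By Lemma 2.3(a), a cusp common to two such planes is integral in both or in neither.

We use the following *run*. Let $(u,v)$ be a basis of $L_-(V)$, with $u$ special and $u\notin R^2$. Let $r=r(V,u)$, and let $n\geq1$ be least such that $V_n=\langle u,t^nv\rangle$ is nondegenerate. For $1\le j\le n$, Lemma 2.2 shows inductively that $V_j$ has level $\tau$, that $u$ is primitive in $L_-(V_j)$, and that $t^jv$ is primitive in $L_+(V_j)$. Hence $n\le r$, and $u$ is special in $V_n$ exactly when $n<r$. The cusps $u,v$ are not both special in $V_n$, since $V_n$ is nondegenerate.

*Step 1. All nonintegral cusps of a nondegenerate plane are equivalent.*

Call $(u,v)$ *bad* if $V=\langle u,v\rangle$ is nondegenerate, $(u,v)$ is a basis of $L_-(V)$, $u$ is special, $u\notin R^2$, and $u\not\sim v$. Nondegeneracy forces $v\notin L_+(V)$, so $v$ is nonspecial. By (M), the last condition therefore says that $u$ is inequivalent to the nonspecial cusps of $V$. We must show that there are no bad pairs.

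Take a bad pair with $r=r(V,u)$ minimal, and perform its run. If $n<r$, then $u$ is special in $V_n$ and $v$ is not. This gives a bad pair of depth $r-n$, which is impossible. So $n=r$ and $u$ is nonspecial in $V_r$. By (M), $v$ is special in $V_r$.

Thus $(t^rv,u)$ is a basis of $L_-(V_r)$. It is bad, because $v\notin L_+(V)$ implies $v\notin R^2$. Its depth is again $r$. Indeed $\langle t^rv,t^ju\rangle=t^jV_{r-j}$, and $t^{r-j}v\in L_+(V_{r-j})$ holds for $j<r$ but fails for $j=r$.

The bad pairs of depth $r$ are therefore stable under $(u,v)\mapsto(t^rv,u)$. They are also stable under $(u,v)\mapsto(u,v\pm u)$ and under multiplication by $t^{\pm1}$. So they are stable under $(u,v)\mapsto(v+u,t^{-r}u)$ and its inverse. Lemma 2.5 gives $u\in R^2$, a contradiction.

*Step 2. The same holds in a degenerate plane.*

Let $(u,v)$ be a basis of $L_+=L_-$. If both cusps are nonintegral, the run and Step 1 give $u\sim v$. They cannot both be integral, since $\tau\ne1$. Now apply (F).

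Every plane $V$ of level $\tau$ thus has nonintegral cusps, and they lie in a single class $\mathcal C(V)$.

*Step 3. Two planes with a common cusp $s$ have the same class.*

This is clear if $s$ is nonintegral. Otherwise let $\mathcal V$ be the set of planes of level $\tau$ containing the vector $s$. The cusp $s$ is integral in all of them.

For $V\in\mathcal V$, complete $s$ to a basis $(s,v)$ of $L_-$. Then $\langle s,tv\rangle\in\mathcal V$. The cusp $v$ is nonintegral because $\tau\ne1$, so $\mathcal C(\langle s,tv\rangle)=\mathcal C(V)$. This raises $m$ by one, and symmetrically we can lower $m$.

So for every $j$ there is $W\in\mathcal V$ with $m(W)=j$ and $\mathcal C(W)=\mathcal C(V)$. For $a\in A$, the map $T_{at^{-j}}$ preserves $W$, hence $\mathcal C(V)$. Therefore every $T_f$ preserves $\mathcal C(V)$. By Lemma 2.3(b), $\mathcal C$ is constant on $\mathcal V$.

*Step 4. Conclusion.*

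Let $g\in G$. The Euclidean algorithm in $\Lambda$ joins $\infty$ to $g\infty$ by a chain of planes. Choose a chain of links joining them whose planes have level $\preceq\tau$, with $\tau\in A$ minimal.

Suppose $\tau\ne1$, and consider a maximal block of consecutive planes of level $\tau$. Each of its two end cusps lies in a plane of lower level; note that cusps in $G\infty$ lie in planes of level $1$. By Lemma 2.3(a), these cusps are nonintegral in the end planes of the block. By Step 3 they are equivalent. Replacing every such block contradicts minimality.

So $\tau=1$. The cusps of a plane of level $1$ form a set $g'GL_2(A)\infty\subset g'H\infty$. The sets $g'H\infty$ partition $G\infty$, because $H$ contains the stabilizer of $\infty$. Hence $g\infty\in H\infty$ and $g\in H$. ∎

## 4. Proof of Theorem A

Take $A=\mathbb Z$ and $H=GE_2(R)$, and order by absolute value. We verify (M).

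Let $V$ be nondegenerate. Its special cusps are pairwise nonadjacent in the Farey graph of $L_+$. By (F), it suffices to show $e_1\sim_{\tau(V)}e_2$ for a basis $e_1,e_2$ of $L_+$ with both cusps nonspecial. In these coordinates $L_-$ has covolume $1$.

We claim that $L_-$ has a nonzero point in the open square $(-1,1)^2$. Otherwise Minkowski's linear forms theorem gives points $(1,\alpha)$ and $(\beta,1)$ of $L_-$ with $|\alpha|,|\beta|<1$. Their determinant $1-\alpha\beta$ is an integer in $(0,2)$. So they form a basis of $L_-$, and $\alpha\beta=0$. Then $e_1$ or $e_2$ is special, a contradiction.

Thus some primitive $w\in L_-$ has $|[e_i,w]|<1$ for $i=1,2$. For each $i$, either $e_i$ and $w$ are the same cusp, or $\langle e_i,tw\rangle$ has smaller level than $V$ by Lemma 2.2(a). Hence $e_1\sim w\sim e_2$. Proposition 3.1 gives $SL_2(R)=E_2(R)$.

The group generated by the four stated matrices contains $E_{12}(a)E_{21}(-a^{-1})E_{12}(a)$ for $a=1$ and $a=t^{-1}$. So it contains $\operatorname{diag}(t,t^{-1})$, and conjugation gives all $E_{12}(t^j)$ and $E_{21}(t^j)$. ∎

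## 5. Proof of Theorem B

Let $k=\mathbb F_q$ have characteristic $p$, and let $A=k[y^{\pm1}]$. Put $\deg a=\dim_kA/aA$, extended additively to $K^\times$. Order $K^\times/A^\times$ first by degree, and then lexicographically by valuations.

We use two published results.

* **Vaserstein–Liehl** ([Va, Li]; see [Hu, Theorem 2.1]). For a nonzero ideal $J\subset A$, the groups $E_{12}(J)$ and $E_{21}(A)$ generate $\{g\in SL_2(A):g_{12},\ g_{11}-1,\ g_{22}-1\in J\}$.
* **Weil** (see [Ro]). Let $\chi$ be a primitive Dirichlet character of $k[y]$, trivial on $k^\times$, with modulus of degree $d\ge2$. Then $\sum_{f\text{ monic}}\chi(f)T^{\deg_y f}=(1-T)\prod_{i=1}^{d-2}(1-\sqrt q\,\zeta_iT)$ with all $|\zeta_i|=1$.

### 5.1. Cusps in one plane

For a plane $V$, choose a basis with $[e_1,e_2]=1$ and
$$L_+=Ae_1+Ae_2,\qquad L_-=AN^{-1}e_1+ANe_2,$$
where $N\in k[y]$ and $N(0)\ne0$. Put $n=\deg N$. For $x=ae_1+be_2\in L_+$ and $w=cN^{-1}e_1+dNe_2\in L_-$, write $b=b(x)$ and $c=c(w)$. Then
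$$[x,w]=(adN^2-bc)/N .$$
Define $\sigma(u)$ by $u_-=\sigma(u)u_+$, so that $\sigma(u)=N/\gcd(b(u_+),N^2)$. Call $u$ *balanced* if $\deg\sigma(u)=0$, and *generic* if $b(u_+)$ is prime to $N$.

Write $u\approx v$ if $u$ and $v$ are joined by a chain of planes whose levels have degree less than $\deg\tau(V)$. By Lemma 2.2(a), $\deg[u_+,v_-]<0$ implies $u\approx v$.

**Lemma 5.1.** Suppose $n\ge1$.

(a) Primitive vectors $x,x'\in L_+$ satisfy $x\approx x'$ if $b(x),b(x')$ are prime to $N$ and congruent modulo $N^2$. The same holds for $L_-$ and $c$.

(b) Every unbalanced cusp is $\approx$-equivalent to a generic cusp. Every nonspecial cusp is $\sim_{\tau(V)}$-equivalent to a generic cusp.

(c) If $n\ge2$ or $q=p$, all unbalanced cusps are $\approx$-equivalent.

*Proof.* Call $(x,w)\in L_+\times L_-$ a *minimal pair* if $[x,w]=1/N$. Then $(x,Nw)$ is a basis of $L_+$, $(Nx,w)$ is a basis of $L_-$, and $x\approx w$. Also $b(Nw)\equiv0\pmod{N^2}$. A primitive $x\in L_+$ belongs to a minimal pair exactly when it is generic.

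(a) For $\alpha\in A$, the moves $x\mapsto x+\alpha Nw$ and $w\mapsto w+\alpha Nx$ preserve minimal pairs and their $\approx$-classes. They multiply the basis $(x,Nw)$ on the right by $E_{21}(\alpha)$ and $E_{12}(\alpha N^2)$. By Vaserstein–Liehl, they carry $x$ to any primitive vector $fx+gNw$ with $f\equiv1\pmod{N^2}$. The vector $x'$ has this form. The other sign is symmetric.

(b) If $\sigma(u)\succ1$, complete $u_-$ to a basis $(u_-,w)$ of $L_-$ with $c(w)$ prime to $N$. Then $[u_+,w]=\sigma(u)^{-1}$, and $w$ belongs to a minimal pair. If $\sigma(u)\prec1$, complete $u_+$ to a basis of $L_+$ by a generic $x$. Then $[x,u_-]=\sigma(u)$. In both cases apply Lemma 2.2(a).

(c) By (a), $\approx$ induces an equivalence relation on $\Omega=(A/N^2)^\times$. Let $\Omega_0$ be the subgroup of those $f$ with $fb\approx b$ for all $b$. We show $\Omega_0=\Omega$.

For a minimal pair $(x,w)$ and $f$ prime to $N$, the vector $x'=fx+Nw$ is primitive, and
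$$b(x')\equiv fb(x)\pmod{N^2},\qquad [x',w]=f/N.\tag{2}$$
So $\Omega_0$ contains every $f$ prime to $N$ with $\deg f<n$. In particular it contains $A^\times$ and maps onto $(A/N)^\times$. It remains to show $1+NA\subset\Omega_0$.

For a prime $\pi\mid N$, the vectors $w'=Nx+(N/\pi)w\in L_-$ and $x''=(1+\alpha\pi N)x+\alpha Nw\in L_+$ are primitive, and $[x,w']=[x'',w']=1/\pi$. Hence $1+\pi NA\subset\Omega_0$. There are now four cases.

*$N$ has two distinct prime factors.* The subgroups $1+\pi NA$ then generate $1+NA$.

*$N=\pi^e$ with $e\ge2$.* For polynomials $f$ of degree less than $\deg\pi$ we have
$$(1+\pi)(1+fN/\pi)=(1+\pi+fN/\pi)+fN .$$
The three polynomials in parentheses lie in $\Omega_0$. So $\Omega_0$ contains an element congruent to $1+fN$ modulo $\pi N$, which suffices.

*$N$ is prime and $n\ge2$.* A nontrivial character $\chi$ of $\Omega/\Omega_0$ would be primitive modulo $N^2$. Its $L$-function would be congruent to $(1-qT)^{-1}$ modulo $T^n$. Taking logarithms in Weil's formula gives
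$$\sum_{i=1}^{2n-2}\zeta_i^{\,j}=-(q^{j/2}+q^{-j/2})<-2\qquad(1\le j<n).$$
This is impossible, because it implies
$$0\le\sum_i\bigl|1+\zeta_i+\dots+\zeta_i^{n-1}\bigr|^2<n(2n-2)-4\sum_{j=1}^{n-1}(n-j)=0 .$$

*$N=y-\gamma$.* The map $\lambda(b)=(y\,b'/b)(\gamma)$ induces an isomorphism
$$\Omega/A^\times\cong k/\mathbb F_p.\tag{3}$$
This group is trivial if $q=p$. ∎

For $q=p$, Lemma 5.1 proves (M) with $H=GE_2(R)$. Hence $SL_2(R)=E_2(R)$ in that case.

### 5.2. The planes with $n=1$

**Lemma 5.2.** If $n=1$ and $\deg\tau(V)\ge2$, all nonspecial cusps of $V$ are $\approx$-equivalent.

*Proof.* We may assume $q\neq p$, so $q\ge4$. Consider only planes whose level has a fixed degree $D\ge2$.

*Arrows.* An *arrow* $(V;u,v)$ consists of a plane and two of its cusps such that $u\not\approx v$ and the *ratio* $e=[u_+,v_-]$ has degree $0$ but is not a unit. It goes from level $\tau(V)$ to level $e\tau(V)$. Its *reverse* is the arrow $(V';tv,u)$ of ratio $e^{-1}$, where $V'=\langle u,tv\rangle$.

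Both $\kappa=[u_-,v_-]=e\sigma(u)$ and $[u_+,v_+]=e/\sigma(v)$ lie in $A$. So $u$ is balanced exactly when the first is a unit, and $v$ exactly when the second is. Since $e\in N^{-1}A\setminus A$, there are two types of arrows.

* Type I: $n=1$. Then $N=\pi$ and $e=\pi'/\pi$ for distinct primes of degree one. Also $\sigma(u)=\pi$, $\sigma(v)=\pi^{-1}$ and $\kappa=\pi'$.
* Type II: $n\ge2$. By Lemma 5.1(c), one of $u,v$ is balanced and inequivalent to the unbalanced cusps.

Call an arrow *half-tight* if $v$ is unbalanced, and *tight* if its reverse is also half-tight. A half-tight arrow of type II has $\kappa=1$. By Lemma 2.2(b), the reverse of an arrow is half-tight if and only if $r(V,u_+)=1$.

*Rotation.* We first note:

$(*)$ Let $u$ be balanced and nonspecial, and let $(u_-,w)$ be a basis of $L_-$. The $a\in A$ for which $w+au_-$ is balanced lie in one residue class modulo some prime.

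Indeed, put $e=\sigma(u)^{-1}$. For such $a$ we have $(w+au_-)/e\in L_+$. Two such values therefore satisfy $a-a'\in e^2A$, and $e$ has a nontrivial numerator.

Given a half-tight arrow and a prime $\rho$, there is $a\in A\setminus\rho A$ such that $\tilde v=v_-+au_-$ is primitive in $L_-$, unbalanced, and $\approx v$. In type II use $(*)$ and Lemma 5.1(c). In type I, primitivity excludes only one class modulo $\pi'$, and $c(\tilde v)\equiv c(v_-)\pmod{N^2}$, so Lemma 5.1(a) applies. In both cases $a$ exists because $q\ge3$. Replacing $v$ by $\tilde v$ preserves the ratio and preserves tightness.

*Claim 1. If there is a tight arrow from $\tau$ to $e\tau$, then there are arrows of type I in both directions between these levels. In particular $e=\pi'/\pi$. Moreover $\tau$ has no prime factors other than $\pi,\pi'$.*

Consider all tight arrows between the two levels, in either direction. Let $\rho$ be a prime dividing none of their $\kappa$. Represent each arrow by vectors $(u,v)$ with $v$ primitive in $L_-$ and $[u,v]\in A^\times$. Then $u_-=\kappa u$, so $(u,v)$ is a basis of $L_-$ over the localization $A_\rho$.

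Reversal replaces $(u,v)$ by $(tv,u)$, by Lemma 2.2(b). Rotation replaces it by $(u,v+a'u)$ for some $a'\in A_\rho^\times$. Alternating these operations in both directions, and rescaling by $t$, gives a sequence as in Lemma 2.5 over $A_\rho$ with $r=1$. Hence $\rho$ divides neither $\tau$ nor $e\tau$.

So every prime dividing $\tau$ or $e\tau$ is the $\kappa$ of a type I arrow between these levels, that is, the numerator of its ratio. There are at least two such primes, from the numerator and the denominator of $e$. The claim follows.

*Claim 2. If there is a half-tight arrow from $\tau$ to $e\tau$, there is a tight arrow of ratio $e^{\pm1}$ starting at a level in $\tau e^{\mathbb Z}$.*

Among the half-tight arrows with such a ratio and level, choose one with $r=r(V,u_+)$ minimal. This depth is finite, since $u_+\in R^2$ would give $u_+\in L_-$ and a ratio in $A$.

Suppose $r>1$. Then $u$ is balanced in $V'$, so the reverse has type II. In $V'$ the cusp $u$ has depth $r-1$. The cusp $tv$ has depth $1$, because the original arrow is half-tight. One of these two cusps is balanced, has $\sigma=e^{\pm1}$, and is inequivalent to the unbalanced cusps. By $(*)$ it is the first cusp of a half-tight arrow, contradicting minimality. So $r=1$ and the arrow is tight.

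*Conclusion.* Suppose $V$ has $N=\pi=y-\gamma$ and has inequivalent nonspecial cusps. By Lemma 5.1 there are inequivalent $b_1,b_2\in\Omega$. By (3), $\lambda(b_2/b_1)\notin\mathbb F_p$.

As $\gamma'$ runs through $k\setminus\{0,\gamma\}$, the value $\lambda(y-\gamma')=\gamma/(\gamma-\gamma')$ runs through $k\setminus\{0,1\}$. So there are $p\ge2$ primes $\pi'=y-\gamma'$ with $\pi'b_1\in b_2A^\times$ in $\Omega$. For each of them, (2) gives a half-tight arrow in $V$ of ratio $\pi'/\pi$. Applying Claims 2 and 1 to two different $\pi'$ shows that $\tau(V)=\pi^D$.

These claims also give type I arrows in both directions between two levels $\tau_1$ and $\tau_1\pi'/\pi$. Applied to their planes, the previous paragraph gives $\tau_1=\pi^D$ and $\tau_1\pi'/\pi=\pi'^D$. Thus $D=1$, a contradiction. ∎

### 5.3. Finite generation

By Lemmas 5.1 and 5.2, condition (M) can fail only for planes with $n=\deg\tau(V)=1$. For a minimal pair $(x,w)$ in such a plane, $\langle x,tw\rangle$ has level $1$. Up to $G$, the plane $V$ is therefore determined by two primitive vectors of $A^2$ whose determinant has degree one. So these planes form finitely many $G$-orbits.

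In a representative of each orbit, the nonspecial cusps form finitely many $\approx$-classes, by Lemma 5.1. Here $\approx$ uses only planes of level $1$, so each class lies in a set $g_i\,GE_2(R)\infty$. Let $H$ be generated by $GE_2(R)$ and these finitely many $g_i$. Then (M) holds, and $H=G$.

The group $R^\times$ is finitely generated and generates $R$ additively. So $GE_2(R)$ is finitely generated, and hence so is $G$. The finite index subgroup $R^\times SL_2(R)$ of $G$ maps onto $SL_2(R)/\{\pm1\}$. Hence $SL_2(R)$ is finitely generated. This proves Theorem B. ∎

## 6. Proof of Theorem C

We may assume that $k$ is algebraically closed. Let $A=k[y^{\pm1}]$ and $\partial=y\,d/dy$, and write $\mathbb Z$ for its image in $k$.

### 6.1. The product of trees

Let $T_+$ and $T_-$ be the Bruhat–Tits trees of $K(t)$ at $t=0$ and $t=\infty$ [Se]. As in Lemma 2.1, a vertex $\alpha$ of $T_+$ is given by a module $P=bA[t]^2$ with $b\in G$, up to powers of $t$. Its neighbours are given by $b\gamma\operatorname{diag}(1,t)$ with $\gamma\in SL_2(A)$, and are indexed by $\mathbb P^1(A)$. Vertices $\beta$ of $T_-$ are likewise given by modules $Q=b'A[t^{-1}]^2$. Let $o=(\alpha_0,\beta_0)$ be the vertex with $b=b'=1$.

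A vertex $x=(\alpha,\beta)$ of the square complex $T_+\times T_-$ defines a rank two bundle on $\mathbb P^1_A$, up to twist. Over a point of the base, this bundle splits as $\mathcal O(i)\oplus\mathcal O(j)$. Call $|i-j|$ the *gap* at that point. Passing to a neighbour is an elementary modification. It changes the gap by $\pm1$, and when the gap is positive exactly one direction raises it.

Call $x$ *even* or *odd* according to the parity of its gaps. Each square has two even corners, and they are opposite.

For even $x$, normalize the bundle to have degree $0$. For large $l$,
$$\mathsf D:\ P/t^lA[t]^2\ \oplus\ t^{-1}Q/t^{-l}A[t^{-1}]^2\longrightarrow R^2/(t^lA[t]^2+t^{-l}A[t^{-1}]^2)$$
is a map of free modules of equal rank, with cokernel $R^2/(P+t^{-1}Q)$. Put $\tau_x=\tau(\alpha,\beta)=\det\mathsf D$. It is defined up to a unit, and it vanishes exactly where the gap is positive.

A plane $V=\langle u,v\rangle$ gives the vertex $x=(M_+,M_-)$, and $\tau_x=\tau(V)$. Moving $\alpha$ in the direction $u$ and $\beta$ in the direction $v$ gives the vertex of $\langle u,tv\rangle$.

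Let $\alpha_1,\alpha_2$ be neighbours of $\alpha$, and let $\beta_1,\beta_2$ be neighbours of $\beta$. For suitable normalizations of $\tau_{ij}=\tau(\alpha_i,\beta_j)$,
$$\tau_{11}\tau_{22}-\tau_{12}\tau_{21}\in(\tau_x^2).\tag{4}$$
To see this, write $\alpha_i$ as the kernel of a linear form $f_i$ on $P/tP$, and $\beta_j$ as $t^{-1}Q+Aw_j$. Then $\tau_{ij}$ is the determinant of $\mathsf D$ bordered by the row $f_i$ and the column $w_j$. By Sylvester's identity, the left side of (4) is $\det\mathsf D$ times the doubly bordered determinant. The latter is a multiple of the determinant attached to $(tP,tQ)$, which is again $\tau_x$.

This construction and (4) apply over any domain in place of $A$, to modules obtained from the standard ones by the steps above.

### 6.2. The value of a path

An edge path in $T_+\times T_-$ is *good* if:

1. each of its vertices has gap at most $1$ at the generic point, and at most $2$ at every $\xi\in k^\times$;
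2. its endpoints, and the vertices where it switches from one tree to the other, are odd or have $\tau_x\in A^\times$.

Consider a passage of a good path through an even vertex $x=(\alpha,\beta)$, and a zero $\xi\in k^\times$ of $\tau_x$. Suppose the passage goes from $(\alpha_1,\beta)$ to $(\alpha_2,\beta)$. Both have gap $1$ at $\xi$. So $\beta$ has a neighbour $\beta'$ such that neither $\tau(\alpha_i,\beta')$ vanishes at $\xi$. Put
$$F=\tau(\alpha_2,\beta')/\tau(\alpha_1,\beta').$$
If the passage goes from $(\alpha,\beta_1)$ to $(\alpha,\beta_2)$, choose $\alpha'$ in the same way and put $F=\tau(\alpha',\beta_1)/\tau(\alpha',\beta_2)$.

The *value* of the path is the sum, over all passages and zeros, of
$$\operatorname{ord}_\xi(\tau_x)\cdot(\partial F/F)(\xi)\ \in\ k/\mathbb Z .$$
It is independent of the choices, by (4) and because $\partial\varepsilon/\varepsilon\in\mathbb Z$ for $\varepsilon\in A^\times$. It is $G$-invariant and additive, and it changes sign when the path is reversed.

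**Proposition 6.1.** A closed good path has value $0$.

*Proof.* Choose finite subtrees $S_\pm$, rooted at $\alpha_0$ and $\beta_0$, whose product contains the path and all the auxiliary vertices chosen above. Orient each square as $[\alpha,\alpha']\times[\beta,\beta']$, starting from an even corner $(\alpha,\beta)$. Both even corners give the same orientation. Since $S_+\times S_-$ is contractible, the path bounds an integral chain $\sum n_\square\,\square$.

*A generic family.* Each nonroot vertex of $S_\pm$ is obtained from its parent using a matrix $\gamma\in SL_2(A)$. Replace these matrices by independent generic ones. We obtain bundles, and functions $\tilde\tau_x$, over a product $\mathcal M$ of copies of $SL_{2,k}$. The units on $\mathcal M$ are constant, so each $\tilde\tau_x$ is defined up to $k^\times$. The original matrices give a morphism $\phi:\mathbb G_m\to\mathcal M$ with $\phi^*\tilde\tau_x=\tau_x$.

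For each vertex, the locus in $\mathcal M$ where its gap is at least $j$ has codimension at least $j-1$. This follows by induction from $o$, since raising a positive gap imposes one condition on a new parameter. In particular $\tilde\tau_x\ne0$.

The functions at the two even corners of a square have no common prime divisor. To check this, consider the corner nearest to $o$, and discard the locus of codimension at least two where its gap exceeds $2$.

* If this corner is odd, its gap is $1$. The two functions then vanish under conditions on two different new parameters.
* If it is even and its function vanishes, its gap is $2$. General values of the two new parameters then give gap $0$ at the opposite corner.

*A symmetric differential.* On $\mathcal M$ consider the rational section of $\operatorname{Sym}^2\Omega^1$
$$\Sigma=\sum_\square n_\square\ d\log\tilde\tau_x\cdot d\log\tilde\tau_{x'},$$
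where $x,x'$ are the even corners of $\square$. For $\xi\in k^\times$ put
$$\Sigma_\xi=\Sigma-\sum d\log\tilde\tau_x\cdot d\log\tilde F .$$
The sum is over the passages with $\tau_x(\xi)=0$, and $\tilde F$ is formed from the $\tilde\tau$ as $F$ was from the $\tau$.

We claim that $\Sigma_\xi$ is regular at $\phi(\xi)$. Since $\mathcal M$ is smooth, it suffices to check regularity along each prime divisor $Z$ through $\phi(\xi)$.

Let $\tilde\tau_x$ vanish on $Z$, where $x=(\alpha,\beta)$. The terms of $\Sigma_\xi$ containing $d\log\tilde\tau_x$ add up to
$$d\log\tilde\tau_x\cdot d\log\Pi,\qquad \Pi=\prod_{\alpha',\beta'}\tilde\tau(\alpha',\beta')^{n(\alpha',\beta')},$$
where $\alpha',\beta'$ run over neighbours of $\alpha,\beta$. All factors of $\Pi$ are units along $Z$.

The integer matrix $n(\alpha',\beta')$ has zero row and column sums. Indeed, in the contribution of $\Sigma$, the row sum at $\alpha'$ is the multiplicity in the path of the edge from $x$ to $(\alpha',\beta)$. The column sum at $\beta'$ is minus the multiplicity of the edge from $x$ to $(\alpha,\beta')$. The factors $\tilde F$ cancel exactly these sums.

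So $\Pi$ is a product of cross-ratios $\tilde\tau_{11}\tilde\tau_{22}/(\tilde\tau_{12}\tilde\tau_{21})$. By (4), $\Pi\in k^\times(1+\tilde\tau_x^2\mathcal O_{\mathcal M,Z})$. Hence $d\log\Pi$ is divisible by $\tilde\tau_x$, and the claim follows.

*Residues.* We have $\Sigma_\xi=\Sigma$ for almost all $\xi$. So $\phi^*\Sigma=h(y)(dy/y)^2$ is defined, with $h\in K$. By the claim, the value of the path is $\sum_{\xi\in k^\times}\operatorname{Res}_\xi h\,dy/y$. By the residue theorem, it remains to show that the residues at $0$ and $\infty$ lie in $\mathbb Z$.

Some $\tau_x$ off the path may be zero, so we perturb $\phi$. Since $\mathcal M$ is smooth and irreducible, the point $\phi\in\mathcal M(K)$ lifts to a point of $\mathcal M(K[[\epsilon]])$ at which no $\tilde\tau_x$ is zero. Let $f_x\in K^\times$ be the lowest nonzero coefficient of $\tilde\tau_x$ there.

Extend $\partial$ coefficientwise to $K((\epsilon))$, and evaluate the pullback of $\Sigma$ on it. Since $\Sigma$ is regular at $\phi$, setting $\epsilon=0$ gives
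$$h=\sum_\square n_\square\,\frac{\partial f_x}{f_x}\,\frac{\partial f_{x'}}{f_{x'}} .$$
Each $\partial f/f$ is regular at $0$ and $\infty$, with values in $\mathbb Z$. So both residues lie in $\mathbb Z$. ∎

### 6.3. The homomorphism

**Lemma 6.2.** For every $g\in G$ there is a good path from $o$ to $go$. If $g\in GE_2(R)$, there is one of value $0$.

*Proof.* The group $GE_2(R)$ is generated by $GL_2(A)$, which fixes $o$, and by $\operatorname{diag}(1,t)$, which moves $o$ to the opposite corner of a square. So for $g\in GE_2(R)$ there is a path from $o$ to $go$ whose even vertices all have level $1$. Such a path is good and has value $0$.

As $GE_2(R)$ is transitive on the vertices of $T_+$, we may now assume $g\alpha_0=\alpha_0$. Let $S$ be the geodesic from $\beta_0$ to $g\beta_0$. Construct a path $\alpha_0,\alpha_1,\dots$ in $T_+$ by choosing at each step a direction that, for every $\beta\in S$:

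* lowers the generic gap of $(\alpha_i,\beta)$ if it is positive;
* if that generic gap is at most $1$, lowers the gap at each of the finitely many $\xi$ where it is at least $2$.

These conditions exclude only finitely many directions in $\mathbb P^1(k)\subset\mathbb P^1(A)$.

For each $\beta\in S$, the vertices $(\alpha_i,\beta)$ eventually satisfy condition 1, and they then continue to satisfy it. For $\beta_0$ and $g\beta_0$ they satisfy it from the start. So for large odd $i$ the path
$$(\alpha_0,\beta_0)\to(\alpha_i,\beta_0)\to(\alpha_i,g\beta_0)\to(\alpha_0,g\beta_0)$$
is good. ∎

Define $-\Phi(g)$ as the value of any good path from $o$ to $go$. By Proposition 6.1 and $G$-invariance, $\Phi$ is a well-defined homomorphism, and $o$ may be replaced by any vertex in its orbit. By Lemma 6.2, $\Phi$ is trivial on $GE_2(R)$.

It remains to evaluate $\Phi$ on $C=C(c)$. Put $Y=y-1$, $u=(1,0)$, $w=(t,Y)$ and $s=w-u$. Then $Cx=x+c\det(s,x)s$. So $C$ preserves the plane $V=\langle u,w\rangle$, and
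$$Cw=(1-cY)w+cYu .$$
The plane $\langle w,tu\rangle=\langle(0,1),(t,0)\rangle$ has level $1$, and Lemma 2.2(a) gives $\tau(V)=Y$. Let $(\alpha,\beta)$ and $(\alpha_1,\beta_1)$ be the vertices of $V$ and $\langle w,tu\rangle$. The path
$$(\alpha_1,\beta_1),\ (\alpha_1,\beta),\ (\alpha,\beta),\ (C\alpha_1,\beta),\ (C\alpha_1,C\beta_1)$$
is good. Only its middle vertex contributes, at $\xi=1$. Taking $\beta'=\beta_1$ and using Lemma 2.2(a), we get
$$F=[Cw,u]/[w,u]=1-c(y-1).$$
The value of the path is $(\partial F/F)(1)=-c$. Hence $\Phi(C(c))=c$, which proves Theorem C. ∎
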